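\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T_{\mathrm{opt}}}
\newcommand{\tour}{\operatorname{tour}}

\begin{document}
\title{Optimal Online Exploration of Polygons\\ with Uncolored Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
A robot with vision has to see every point of an unknown polygon with at most
$h$ holes and return to its start. We give a deterministic
$O(h+1)$--competitive strategy for this task. The best previous factor, due to
Georges, Hoffmann and Kriegel, was $(h+c_0)!$ and required a separate color for
every hole. Our strategy needs no colors, and so it confirms a conjecture of
Deng, Kameda and Papadimitriou. We also prove a lower bound of $\Omega(h)$ that
holds with colors. Hence the best deterministic ratio is $\Theta(h)$ in both
models.
\end{abstract}

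\section{Introduction}

Let $\PP$ be a closed polygon with at most $h$ holes and let $s$ be a point of
its outer boundary. Two points see each other if the segment between them lies
in $\PP$. A point robot starts in $s$, knowing only $h$. At every moment it
receives its \emph{view}: the set of points it sees, with the wall points among
them marked. It has to see all of $\PP$ and come back to $s$. Let $\T$ be a
shortest closed tour through $s$ that sees $\PP$. A strategy is
$\mathcal C$--competitive if its tour is never longer than $\mathcal C|\T|$.
Only the distance traveled is charged, not computation.

Deng, Kameda and Papadimitriou \cite{DKP} obtained the ratio $O(h)$ for
orthogonal polygons with $h$ holes. They conjectured \cite{DKP-FOCS} that
general polygons admit a competitive strategy for each fixed $h$. For $h=0$ we
use the following result of Hoffmann, Icking, Klein and Kriegel as a black box.

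\begin{theorem}[\cite{HIKK}]\label{hikk}
There is a deterministic $26.5$--competitive strategy, called HIKK, for
exploring a simple polygon from a starting point on its boundary.
\end{theorem}

The work closest to ours is by Georges, Hoffmann and Kriegel \cite{GHK}. They
achieve the factor $(h+c_0)!$, with $c_0$ a constant, if colors tell the robot
to which hole each wall belongs. Without colors they leave the conjecture open
even for $h=1$, and we know of no later improvement for general polygons.
Albers, Kursawe and Schuierer \cite{AKS} proved a lower bound of
$\Omega(\sqrt h)$, valid for rectangular holes and randomized strategies.

More is known in related settings. Kalyanasundaram and Pruhs \cite{KP} studied
searching and mapping among $h$ convex obstacles of aspect ratio $\alpha$, with
bounds of order $\min\{h,\sqrt{h\alpha}\}$. A linear dependence on the number of
thin obstacles thus already appears there. Gul et al.\ \cite{GTSC} explore the
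exterior of one convex obstacle with a constant ratio. Czyzowicz et al.\
\cite{CILP} bound the tour in terms of perimeter and diameter, both of which can
be arbitrarily large compared with $|\T|$. Online graph exploration now has a
constant--competitive algorithm \cite{BCZ}, but there the optimum has to visit
every vertex, whereas a watchman may look from a distance.

Our main result is an $O(h+1)$--competitive strategy for arbitrary uncolored
holes (Theorem~\ref{main}). Section~2 shows that this order is best possible,
even with colors.

In Section~3 we assume that a bound $L\ge|\T|$ is given, and we explore $\PP$ at
cost $O((h+1)L)$ in two phases. Phase~1 learns the part of $\PP$ inside a square
of side $2L$ around $s$. From \cite{GHK} we take the idea of removing holes by
barriers and calling HIKK. Their factorial comes from a recursion over the
holes. We use a \emph{single} run of HIKK instead. Whenever the region seen by
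this run closes around a hole, we rewind the run a little and put a barrier
where it has not yet looked. Phase~2 deals with the region outside the square,
which may be too far away to visit. The robot looks into it through openings in
the square. Their number is not bounded in terms of $h$, but all except $O(h+1)$
of them lead into simple polygons, and these can be handled together by sweeps.
Section~4 removes the knowledge of $L$ by standard doubling.

% ---------------------------------------------------------------------------
\section{Lower Bound}

As in \cite{AKS}, the adversary repeatedly continues its construction inside a
region that the robot has not seen.

\begin{theorem}\label{lower}
For $h\ge5$, every deterministic strategy for polygons with at most $h$ holes
has competitive ratio at least $\frac2{13}\lfloor\frac{h-2}3\rfloor$. This holds
even for colored triangular holes in a rectangle.
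\end{theorem}

\begin{proof}
Put $k=2\lfloor(h-2)/3\rfloor$ and $H=k+4$. We call $y$ the \emph{depth} and
$x/y$ the \emph{drift} of a point $(x,y)$. The drift of a segment is
$\Delta x/\Delta y$. The actual instance is the image of the following one under
$(x,y)\mapsto(\eta x,y)$ with tiny $\eta$. This preserves visibility and makes
the horizontal movement of our offline tour negligible.

\emph{The room.} Take $[-W,W]\times[0,H+3]$ with $W$ large, and let $s=(W,H+2)$
and $o=(0,0)$. For $1\le i\le k+1$ let $a_i$ be the point of drift $i$ on the
line $\Lambda\colon x=2(k+1)(y-1)$. Its depth $d_i$ lies in $(1,2]$. \emph{Slat}
$i$ is a very thin triangular hole with apex $a_i$ and a horizontal base at
depth $H+2$. Its right side passes through the point of drift $i+1$ and depth
$H$. The point of this side at depth $y$ has drift
\[
 i+\frac{1/d_i-1/y}{1/d_i-1/H}\enspace .
\]
This value increases with $y$, is at least $i+\frac12$ for $y\ge4$, and stays
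below $i+2$. So the slats are disjoint, and they lie on the side of $\Lambda$
opposite to $o$ and $s$. The part of the room on the side of $o$ is the
\emph{chamber}. Between slats $j$ and $j+1$ lies the convex \emph{corridor}
$C_j$. The polygon outside the chamber is a union of convex pieces touching the
line $y=H+2$, so it is seen from this line.

Consider a sight line from $o$ that reaches depth $4$. Either its drift is in
$I_0=[-W,1]$ or $I_{k+1}=[k+\frac32,W]$, or its drift is in
$I_j=[j+\frac12,j+1]$ with $1\le j\le k$ and it ends in $C_j$ at depth at most
$H$. Let $J_j$ be $I_j$ enlarged by $0.1$ at both ends. Let the \emph{zone}
$Y_j$ be the part of $C_j$ with depth in $[4,H+1]$. By compactness, a small
half--disc $B$ around $o$ has the following properties.
\begin{itemize}
\item[(1)] A sight line from $B$ to a point $q$ of depth at least $4$ has its
drift in some $J_j$. If $1\le j\le k$, then $q\in Y_j$.
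\item[(2)] For $1\le j\le k$, a point $y_j\in C_j$ of depth $H-1$ and drift
slightly below $j+1$ sees all of $B$, along segments with drift in $J_j$.
\end{itemize}

\emph{Blockers.} Put $m=k/2+5/4$. The interval $[m-0.1,m+0.1]$ lies strictly
between $J_{k/2}$ and $J_{k/2+1}$. For $0\le j\le k+1$ choose a segment of drift
$m$ in $\{y>0\}$ whose points have drifts that cover a neighborhood of $J_j$ and
avoid the other $J_i$. Thicken it to a triangle $\Delta_j$ with the same
property. Its apex is its point of least depth, its base is horizontal, and its
other sides have drifts within $0.1$ of $m$. There is $r\in(0,1)$ such that all
rays of increasing depth that start at a point $p$ of depth at least $0$ satisfy
the following.
\begin{itemize}
\item[(3)] If $|p|<r$ and the drift is in $J_j$, the ray meets the interior of
$\Delta_j$.
\item[(4)] If the drift is in $J_i$, $i\ne j$, and the ray meets $\Delta_j$,
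then $r\le|p|\le1/r$.
\end{itemize}
The $t$--th \emph{blocker} will be the hole $\varepsilon r^{3t}\Delta_{j_t}$,
where the adversary picks $j_t$. By (4) it lies in
$A_t=\{\varepsilon r^{3t+1}\le|p|\le\varepsilon r^{3t-1}\}$. These annuli are
disjoint. We take $\varepsilon$ so small that all blockers and their shadows
from $s$ lie in $B$.

\emph{The adversary.} Start with $j_1=0$ and $j_2=k+1$. Whenever the robot
enters a new zone $Y_j$, add the next blocker with index $j$. Do this for the
first $k/2-1$ zones, and stop if the robot reaches depth $4$. Suppose that there
are $t$ blockers, and that the robot has entered only blocked zones and has not
reached depth $4$. By (1) and (3), it has seen no point with
$|p|<\varepsilon r^{3t+1}$. So the next blocker is consistent with all earlier
views, colored or not. To see $o$, the robot must reach depth $4$ or enter $k/2$
zones. Either way its tour has length at least $k$. There are at most
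$3k/2+2\le h$ holes.

\emph{The optimum.} Two zones $Y_a,Y_b$ with $a\le k/2<b$ remain unblocked. Walk
along $y=H+2$ and visit $y_a$ and $y_b$. For small $\eta$ this tour has length
at most $13$, and it sees everything outside $B$. Suppose that a point $p\in B$
of the polygon is hidden from $y_a$ by blocker $t$ and from $y_b$ by blocker
$t'$. By (2) and (4), $p\in A_t\cap A_{t'}$, so $t=t'$. The ray to $y_a$ has
smaller drift than the left side of this blocker and enters the blocker. Hence
$p$ is strictly right of the line through that side. Symmetrically, $p$ is
strictly left of the line through the right side. It also has smaller depth than
the base. So $p$ is inside the blocker, a contradiction.
\qed
\end{proof}

% ---------------------------------------------------------------------------
\section{One Round: Polygons with a Known Length Bound}

In this section the robot is given $L\ge|\T|$. Let $Q$ be the axis--parallel
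square of side $2L$ centered at $s$, and call $N=\PP\cap Q$ the \emph{near
part}. For now we assume that no vertex of $\PP$ lies on $\partial Q$ and no
corner of $Q$ lies on $\partial\PP$. Appendix~\ref{degenerate} removes this
assumption.

The tour $\T$ stays within distance $L/2$ of $s$, and it sees each point of $N$
along a segment in $Q$. Hence $N$ is connected, and each of its points can be
reached from $s$ by a path in $N$ of length at most $3L$. It has at most $h$
holes. All constants hidden in the $O$--notation are universal.

\subsection{How to Bound Tours in a Subpolygon}

A \emph{crosscut} of a polygon is a simple polygonal path that has its ends on
the boundary and otherwise runs in the interior. A \emph{chord} is a straight
crosscut. We begin with two familiar visibility facts, proved in
Appendix~\ref{visibility}.

\begin{lemma}\label{window}
Let $\Gamma$ be a connected subset of a simple polygon $R$. Suppose that the
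shortest path from $y$ to some point of $\Gamma$ is not straight and first turns
at $v$. Let $w$ be the maximal segment in $R$ that prolongs $yv$ beyond $v$.
Then $\Gamma$ sees $y$ if and only if $\Gamma$ meets $w$.
\end{lemma}

\begin{lemma}\label{pocket}
Let $S$ be the set seen from a path in a simple polygon $R$. Then $R\setminus S$
has finitely many components, called \emph{pockets}. Each has the form
$U\setminus\ell$, where $U$ is a simple polygon and $\ell\subset S$ is an edge
of $U$, its \emph{lid}. All other edges of $U$ lie on $\partial R$, and the
angles of $U$ at both ends of $\ell$ are less than $\pi$.
\end{lemma}

In particular, each pocket begins with a thin trapezoid along its lid, whose
legs are walls.

\begin{lemma}\label{euler}
Let interior--disjoint crosscuts divide a polygon with at most $h$ holes into
pieces. Suppose that one piece lies on exactly one side of every crosscut. Then
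all but at most $2h$ crosscuts have on their other side a piece without holes
that borders no other crosscut.
\end{lemma}

\begin{proof}
Let each other piece $C$ have $h_C$ holes and border $k_C$ crosscuts. The Euler
characteristic gives $\sum_C(k_C-1+h_C)\le h$. Unless $k_C=1$ and $h_C=0$, we
have $k_C\le2(k_C-1+h_C)$.
\qed
\end{proof}

We estimate lengths by counting chords, as in the Cauchy--Crofton formula. The
\emph{measure} of a family of chords of direction $\alpha$ is the integral, over
all lines of that direction, of the number of members on the line. The chords
that meet a union $G$ of curves have measure at most its length $|G|$.

Let $R$ be simple and $X\subset\partial R$ finite. Let $\tour_R(X)$ be the
closed curve that joins the points of $X$ in boundary order by shortest paths.
It crosses almost every chord twice if the chord separates $X$, and not at all
otherwise. By the Cauchy--Crofton formula it is therefore a shortest closed
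curve through $X$. Let $\sigma_\alpha$ be the measure of the chords of direction
$\alpha$ that separate $X$. Resolving each segment of the tour along two
directions $\alpha,\beta$ gives
\begin{equation}\label{crofton}
 |\tour_R(X)|\le\frac{2(\sigma_\alpha+\sigma_\beta)}{\sin\angle(\alpha,\beta)}
 \enspace .
\end{equation}

\begin{lemma}\label{offline}
Let $R\subset N$ be a simple polygon containing $s$. Let $F$ be a union of
$O(h+1)$ segments in $N$ that covers $\partial R\setminus\partial N$. Then some
compact connected set $G_0\subset R$ of length $O((h+1)L)$ contains
$(\T\cup F)\cap R$. Moreover, $R$ has a watchman tour through $s$ of length
$O((h+1)L)$.
\end{lemma}

\begin{proof}
Cut any loop in $N$ into pieces of length at most $L$ and join the cut points to
$s$. This shows that loops through $s$ of length at most $7L$ generate
$H_1(N;\mathbb Z_2)$. Choose a basis of at most $h$ such loops. Let $G$ be the
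union of these loops, $\T$, $F$, and a shortest path from $s$ to each segment of
$F$. Then $G$ is connected and $|G|=O((h+1)L)$.

Let $c$ be a chord of $R$ that misses $G$. It misses $F$, so it is a chord of
$N$. A nonseparating chord of $N$ meets some basis loop, so $c$ separates $N$.
The connected set $G$ lies on one side. Consequently, every chord of $R$ that
separates two points of $G\cap R$ meets $G$.

A path in $N$ can leave $R$ only at a point of $F\cap\partial R$. So $G\cap R$
has finitely many components, and each contains $s$ or such a point. Let
$X\subset\partial R$ contain one point of each. By (\ref{crofton}),
$|\tour_R(X)|\le4|G|$, and we take $G_0=(G\cap R)\cup\tour_R(X)$.

Finally, follow a sight line from a point of $R$ towards $\T$. It meets
$\T\cup F$ before it leaves $R$. So $G_0$ sees all of $R$ within $R$, and
traversing $G_0$ twice gives the watchman tour.
\qed
\end{proof}

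\subsection{Phase 1: Learning the Near Part}

The robot maintains a polygon $D$, obtained from $N$ by removing thin trapezoids
called \emph{barriers}. Initially $D=N$. The robot does not know $D$, but it can
compute its view in $D$ from its real view. It feeds these views to HIKK and
follows the resulting path $\gamma$, parametrized by length. Let $S_t$ be the
compact set seen in $D$ from $\gamma[0,t]$.

Call $t$ \emph{clean} if some simple polygon $R\subset D$ contains a
neighborhood of $S_t$ in $D$. We call $R$ a \emph{witness}. The views in $R$ and
$D$ then agree up to time $t$, so $\gamma[0,t]$ is the beginning of a legal run
of HIKK in $R$.

\begin{lemma}\label{clean}
The following are equivalent: (i) $t$ is clean; (ii) $\mathbb R^2\setminus S_t$
is connected; (iii) for every point $c$ inside a hole of $D$, the function
$\arg(z-c)$ has a continuous branch on $S_t$.
\end{lemma}

\begin{proof}
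By Lemma~\ref{pocket}, each pocket of a witness borders its exterior, so (i)
implies (ii). Eilenberg's criterion \cite{E} says that $\arg(z-c)$ has a
continuous branch on a compact set not containing $c$ if and only if $c$ lies in
the unbounded component of the complement. So (ii) implies (iii). Given (iii),
every hole is joined to the exterior by a polygonal path that avoids $S_t$. Some
piece of this path connects two different boundary components. Remove a thin
neighborhood of that piece and repeat until no hole is left. The result is a
witness.
\qed
\end{proof}

By (ii), the robot can test whether a time is clean, and time $0$ is clean.
Times before a clean time are clean. So are times slightly after it, because
limits of sight lines are sight lines. Thus the run is well defined until it
ends or reaches a first time $t^*>0$ that is not clean.

\begin{lemma}\label{barrier}
At time $t^*$ the robot can, at cost $O(L)$, find a time $t\in[t^*-L,t^*)$ and a
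barrier disjoint from $S_t$ whose removal leaves a polygon with one hole less.
Within this cost it can also walk around the barrier and return to $\gamma(t)$.
\end{lemma}

\begin{proof}
Let $p=\gamma(t^*)$, and let $c$ violate (iii) at time $t^*$. For $\tau\le t^*$
and $z$ visible from $\gamma(\tau)$, continue $\arg(\cdot-c)$ along
$\gamma[0,\tau]$ and then along the sight line to $z$. The resulting value
$\varphi(\tau,z)$ is continuous on the compact set of all such pairs. If it
depended on $z$ only, it would be a continuous branch on $S_{t^*}$. Hence
$\varphi(t_1,z)\ne\varphi(t_2,z)$ for some $z$ and some $t_1<t_2$. A witness is
simply connected and does not contain $c$, so $t_2=t^*$.

Take $t\in[t_1,t^*)$ so close to $t^*$ that $\gamma(t)$ sees $p$ and
$\varphi(t,p)=\varphi(t^*,p)$. If the segment $pz$ were contained in $S_t$, it
would lie in a witness for $t$, and the two values at $z$ would agree. Therefore
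\begin{equation}\label{bridge}
 pz\subset D,\qquad p,z\in S_t,\qquad pz\not\subset S_t\enspace .
\end{equation}
The robot picks any $t\in[t^*-L,t^*)$ and $z$ that satisfy (\ref{bridge}).

Let $(y,y')$ be a component of $pz\setminus S_t$. At $y$ this segment enters a
pocket of a witness for $t$, through a lid $\ell$. By the angle condition of
Lemma~\ref{pocket}, it is not parallel to $\ell$. The robot walks to $y$ and
along $\ell$, and so sees a neighborhood of $\ell$. For small $\varepsilon$, the
legs of the trapezoid of height $\varepsilon$ along $\ell$ are walls of $D$, and
$y'$ has distance more than $\varepsilon$ from the line of $\ell$. The barrier
is the part of this trapezoid between heights $\varepsilon/2$ and $\varepsilon$.

The barrier avoids $S_t$, and $yy'$ crosses it exactly once. Since $y$ and $y'$
are also connected within $S_t$, the barrier does not separate $D$. It therefore
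joins two different boundary components, and the number of holes drops by one.
The robot has walked a constant number of segments in $Q$, and it retraces at
most length $L$ of $\gamma$.
\qed
\end{proof}

The robot removes the barrier from $D$ and resets HIKK to its state at time $t$.
No view up to time $t$ has changed, so $t$ is still clean and the run continues.
This happens at most $h$ times.

\begin{lemma}\label{phase1}
Phase~1 ends after total path length $O((h+1)L)$. At that point $D$ is a simple
polygon, the final path $\gamma$ sees all of $D$ within $D$, and the robot has
seen all of $N$.
\end{lemma}

\begin{proof}
Let $t$ be clean for the current $D$, and take any witness. Cut each of its
pockets along a chord parallel and very close to the lid. These are chords of
$D$, and the piece that contains $S_t$ is a simple polygon. By
Lemma~\ref{euler}, all but at most $2h$ of the chords cut off a simple polygon
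from $D$. Attach these simple polygons to the piece. We get a witness $R$ for
which $\partial R\setminus\partial N$ is covered by at most $2h$ chords and $2h$
barrier sides. Lemma~\ref{offline} and Theorem~\ref{hikk}, applied to $R$, give
$t=O((h+1)L)$.

Each of the at most $h$ interruptions adds $O(L)$, including the discarded part
of $\gamma$. So HIKK terminates within the stated length. It has then seen its
whole witness $R$. Thus $R$ is open and closed in $D$, which means $R=D$. The
barriers are convex and were seen from their boundaries.
\qed
\end{proof}

\subsection{Phase 2: Looking Through the Gates}

From now on $R$ denotes the final polygon $D$, which the robot knows. A
\emph{gate} is the closure of a component of the intersection of a side of $Q$
with the interior of $\PP$. A gate is \emph{regular} if it meets neither a
corner of $Q$ nor a barrier. It is then an edge of $R$. A regular gate $g$ is
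\emph{plain} if it cuts off a simple polygon $W_g$ from $\PP$ on the side away
from $N$. By Lemma~\ref{euler}, only $O(h+1)$ gates are not plain. The robot
does not yet know which ones these are.

For the analysis we fix the set $G_0$ of Lemma~\ref{offline}, with $F$
consisting of the barrier sides and the gates that are not plain.

Our goal is to see $W_g$ for every plain $g$. We describe this for the top side
of $Q$, and the other three sides are treated in the same way. Let $\Gamma$ be
the union of the final path $\gamma$ and all later moves, which will stay in
$R$. Then $\Gamma$ is connected and sees all of $R$ within $R$.

\paragraph{Towers.}
We use a decomposition in the spirit of window partitions \cite{S}. Regard $s$
as a vertex of $R$ and draw all horizontal chords that start at vertices. Their
endpoints also count as vertices. The chords divide $R$ into trapezoids,
possibly triangles, whose adjacency graph is a tree. Root it at a trapezoid that
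contains $s$. The \emph{entrance} of a trapezoid is the chord it shares with its
parent. The entrance of the root is $\{s\}$. A trapezoid is \emph{rising} if its
entrance is on its bottom side, and \emph{falling} otherwise.

A \emph{tower} $M$ is the union of a maximal subtree of rising trapezoids. It is
a simple polygon bounded by parts of $\partial R$ and by horizontal chords,
which we call \emph{floors}. Crossing a chord upwards from a rising trapezoid
always leads to a rising child. Hence $M$ lies above each of its floors, and a
nonhorizontal chord of $R$ meets the interior of at most one tower. Every
regular top gate is an edge of a tower.

Let $\Delta_0$ be the trapezoid of $M$ closest to the root. If it is the root,
the \emph{base} of $M$ is $s_M=s$. Otherwise its parent $\Delta'$ is falling, so
the entrance $e$ of $\Delta_0$ and the entrance $e'$ of $\Delta'$ both lie on
the top side of $\Delta'$. The base $s_M$ is then the endpoint of $e$ nearer to
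$e'$.

\paragraph{Probes.}
Let $g$ be a regular top gate of a tower $M$. Let $Z_g$ be the set of points
above the line of $g$ that are joined to $\Gamma$ by a segment running in $R$ up
to $g$ and in $\PP$ beyond. A \emph{probe} of $g$ is a segment $qx$ such that
\begin{itemize}
\item its slope has absolute value greater than $1/4$ (vertical is allowed);
\item its \emph{foot} $q$ lies on $\partial M$ and is not a vertex;
\item it rises through the interior of $M$, crosses the relative interior of
$g$, and continues in the interior of $\PP$ to a point $x\notin Z_g$ above $g$.
\end{itemize}
Its \emph{trace} is the chord of $R$ that contains its part below $g$. The probe
is \emph{right} if $q$ lies on the counterclockwise arc of $\partial M$ from
$s_M$ to $g$, and \emph{left} otherwise.

The robot knows the feet of all probes, since it only has to check whether a ray
leaves $Z_g$ before it meets a wall. As $\Gamma$ grows, probes can only
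disappear. No point of $\Gamma$ is a foot.

\paragraph{The sweeps.}
Let $X_0$ consist of $s$ and the bases of all towers that have a probe. The
robot follows $\tour_R(X_0)$. At the base of each such tower $M$ it performs a
\emph{right sweep}. Like the greedy strategy of \cite{DKP}, this sweep serves
its targets in boundary order. While $M$ has a right probe, the robot repeats
two steps.
\begin{enumerate}
\item Let $q$ be the infimum of the feet of right probes in $M$, in
counterclockwise order from $s_M$. Go to $q$ on a shortest path in $M$. We call
$q$ a \emph{stop}.
\item Advance counterclockwise along $\partial M$ by $\delta$, or to the next
vertex if that is closer. Here $\delta$ is $L$ divided by the total number of
edges of all towers.
\end{enumerate}
After Step~2 no right foot is left at or behind the robot, so the sweep ends
after finitely many steps. The robot returns to $s_M$ and performs the mirror
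image \emph{left sweep}. When all towers are done, no probe is left.

\medskip
For a plain top gate $g$, the union $R\cup W_g$ is a simple polygon. Call an
interior point of $W_g$ \emph{generic} if it lies on no line through two
vertices of $R\cup W_g$.

\begin{lemma}\label{probes}
Let $g$ be a plain top gate of $M$, and let $x\in W_g\setminus Z_g$ be generic.
\begin{itemize}
\item[(a)] There are probes ending in $x$ whose traces come arbitrarily close to
$G_0$.
\item[(b)] If $s_M\in\Gamma$, the probes ending in $x$ are all right or all
left.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The tour $\T$ sees $x$ through $g$. As $\T$ stays within distance $L/2$ of
$s$, the sight line has slope at least $1/3$ in absolute value. Followed from
$x$, it reaches $G_0$ without leaving $R\cup W_g$. It contains at most one
vertex of this polygon. Rotate it slightly about $x$, away from the walls at
that vertex if there is one. This gives the required probes.

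(b) Suppose that a left and a right probe end in $x$. Extended by their traces,
they form a crosscut of $R\cup W_g$, and $s_M$ lies in the part between them. So
the shortest path from $x$ to $s_M$ starts in the closed angle between the
probes. It is not straight, since $x\notin Z_g$. Let $v$ be its first turn.

The triangle bounded by the two probes and $g$ lies in the interior of
$R\cup W_g$. Hence $v$ is strictly below $g$, and $xv$ crosses $g$ in a point
$x'$. Lemma~\ref{window} assigns the same segment $w$ to $x$ and to $x'$. Since
$\Gamma$ sees $x'\in R$, it also sees $x$, a contradiction.
\qed
\end{proof}

By (a), all generic points of $W_g$ have been seen when the sweeps end. The seen
set is closed, so all of $W_g$ has been seen. It remains to bound the length of
the sweeps.

Call a point \emph{pinned} by a set $G\subset R$ if it is joined to $G$ by two
segments in $R$, possibly of length zero, one horizontal and one of slope $1/5$
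or $-1/5$. Pinned points play the role that the angle hull plays in \cite{HIKK}.
Put $G_1=G_0\cup\tour_R(X_0)$.

\begin{lemma}\label{pinned}
Every point of $X_0$ is pinned by $G_0$. Every stop is pinned by $G_1$.
\end{lemma}

\begin{proof}
By compactness, being pinned is preserved under limits of both the point and the
set. So if traces come arbitrarily close to $G_0$, we may argue as if one of
them met $G_0$: attach it by a short path and let the length of that path tend
to zero. Note also that a small parallel shift turns a probe of a plain gate
into a probe on the same side with a generic end.

\emph{Bases.} Let $s_M\in X_0\setminus\{s\}$. Some probe in $M$ has a trace $c$
that meets $G_0$. For a plain gate this is Lemma~\ref{probes}(a), and any other
regular gate is contained in $G_0$. Let $\Delta',e,e'$ be as in the definition
of $s_M$, say with $e'$ left of $e$. The trace lies in $\Delta'$ and its
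descendants. As $G_0$ connects it to $s$, the set $G_0$ meets $e'$. This gives
the horizontal segment.

Next consider the chord that leaves $s_M$ downwards to the left with slope
$1/5$. It separates $s$ from the interior of $M$. If $c$ enters $\Delta'$ at
all, it does so to the right of $s_M$ and is steeper than this chord. So $c$
stays on the side of $M$, and $G_0$ must meet the chord.

\emph{Stops.} Let $q^*$ be a stop of a right sweep in $M$. It is the infimum of
the right feet of one gate $g$. We claim that $g$ has right probes with feet
$q\le f$, where $q$ is arbitrarily close to $q^*$ and the trace $c$ through $f$
meets $G_1$. If $g$ is not plain, take $f=q$. If $g$ is plain, take a right
probe with generic end $x$. Lemma~\ref{probes} provides a right probe ending in
$x$ with the required trace. Let $f$ be its foot, and let $q$ be the earlier of
$f$ and a right foot close to $q^*$. This proves the claim, and it suffices to
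show that $q$ is pinned.

Let $\Delta_0,\dots,\Delta_r$ be the chain of trapezoids of $M$ that leads up to
$g$. The parts of both probes in $M$ run in this chain. A right foot lies on the
right leg of some $\Delta_i$, or on its bottom side to the right of the entrance
(for $i=0$, to the right of $s_M$). Thus $f$ is higher than $q$, or it is at the
same height and not left of $q$. Let $\Delta_i$ be the trapezoid of $q$. Its
horizontal section through $q$ contains $s_M$, meets $c$, or separates $s_M$
from $c$. In each case the section meets $G_1$, which gives the horizontal
segment.

From $q$ draw the segment of slope $-1/5$ upwards to the left until it first
meets $\partial R$. It starts into the interior of $\Delta_i$, between the probe
and the horizontal section, and it stays in $M$. If $q$ lies on a floor, also
draw the segment of slope $1/5$ downwards to the left until it first meets
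$\partial R$. This one stays in the part of $R$ cut off by that floor. The one
or two segments form a crosscut $\lambda$ of $R$. Its \emph{left side} is the
side that contains the points just left of $q$.

The base $s_M$ is on the left side, because it can be reached from those points
through $\Delta_i,\dots,\Delta_0$ without rising. The probe from $q$ is steeper
than $\lambda$ and runs on the right side. At the height of $f$ it passes
through $f$, or to the left of $f$ in the same trapezoid. So $f=q$ or $f$ is on
the right side. Above $f$, the trace $c$ stays right of $\lambda$ because it is
steeper. If $c$ continues below $f$, it passes through a floor. If this is the
floor of $q$, then $c$ again stays right of $\lambda$ because it is steeper.
Otherwise it enters a part of $R$ that $\lambda$ does not visit. Hence
$c\setminus\{q\}$ lies on the right side. Since $G_1$ connects $s_M$ with $c$,
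it meets $\lambda$, and $q$ is pinned. Left sweeps are symmetric.
\qed
\end{proof}

\begin{lemma}\label{sweeps}
The curve $\tour_R(X_0)$ and all sweeps have total length $O((h+1)L)$.
\end{lemma}

\begin{proof}
Let $G\subset R$ be connected, and let $M$ be a tower or $R$ itself. Let
$\mu(M,G)$ be the measure of the chords of $R$ that meet both $G$ and the
interior of $M$, summed over the slopes $0$, $1/5$ and $-1/5$. Let
$X\subset\partial M$ be a finite set of points pinned by $G$, one of which lies
in $G$. We claim that
\begin{equation}\label{local}
 |\tour_M(X)|=O(\mu(M,G))\enspace .
\end{equation}

Write $X=X^+\cup X^-$ according to the slope of the second pinning segment, and
put the point of $G$ into both classes. Consider a chord of $M$ of slope $0$ or
$1/5$ that separates two points of $X^+$, and whose line contains no vertex and
no point of $X$. It extends to a chord of $R$ that also separates them, because
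shortest paths of $M$ are shortest in $R$. Both points are joined to $G$ by
segments parallel to this chord. So $G$ has points on both sides of the chord
and meets it. Now (\ref{crofton}) gives $|\tour_M(X^+)|=O(\mu(M,G))$, and the
same holds for $X^-$. The two tours share a point, and $\tour_M(X)$ is a
shortest closed curve through $X$. This proves (\ref{local}).

By Lemma~\ref{pinned} and (\ref{local}), $|\tour_R(X_0)|=O(|G_0|)$, so
$|G_1|=O((h+1)L)$. Now consider a sweep in a tower $M$, and let $X$ consist of
its stops and $s_M$. An advance in Step~2 is part of $\tour_M(X)$ if the next
stop is on the same edge. So the sweep exceeds $|\tour_M(X)|$ by at most
$2\delta$ per edge of $M$. Almost every chord meets the interior of at most one
tower, hence $\sum_M\mu(M,G_1)\le3|G_1|$. By Lemma~\ref{pinned} and
(\ref{local}), all sweeps together cost $O(|G_1|+L)$.
\qed
\end{proof}

After treating the four sides, the robot has a complete map of $W_g$ for every
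plain gate $g$. It therefore knows which gates are plain. It visits each of the
$O(h+1)$ other gates on a shortest path in $N$, walks along it, and returns to
$s$. This costs $O(L)$ per gate. A point outside $Q$ that lies in no $W_g$ is
seen by $\T$ through one of these gates, so the robot sees it from that gate.
Together with Lemmas~\ref{phase1} and~\ref{sweeps}, this proves the following.

\begin{theorem}\label{round}
There is a universal constant $c_1$ such that, given $L\ge|\T|$, Phases~1 and~2
see all of $\PP$ and return to $s$ with path length at most $c_1(h+1)L$.
\end{theorem}

% ---------------------------------------------------------------------------
\section{General Case: Unknown Tour Length}

\subsection{The Algorithm: $h$--BAGS}

We call the strategy $h$--BAGS, for \emph{BArriers and Gate Sweeps}. The robot
can tell when it has seen all of $\PP$: this is the case exactly when every
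boundary point of the seen set is a wall point. It applies this test at the
start and after each loop or round below, and stops when the test succeeds.

\begin{description}
\item[1. Starting.]
Let $N(L)$ be the intersection of the wedge of $\PP$ at $s$ with the square of
side $2L$ centered at $s$. From its first view the robot chooses $L_0>0$ such
that $N(L_0)$ lies in $\PP$ and the two sides of the wedge are walls within this
square. It walks the loops $\partial N(L)$ for $L=\dots,L_0/4,L_0/2,L_0$. Each
has length at most $11L$, so together they form a fixed curve of finite length.
(This is the usual infinitesimal start of a doubling search. If a positive lower
bound on $|\T|$ is known, take it as $L_0$ and skip this step.)

\item[2. Doubling.]
For $L=2L_0,4L_0,\dots$ the robot executes a \emph{round}, that is, Phases~1
and~2 with parameter $L$. If the path length of the round would exceed
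$c_1(h+1)L$, or if an instruction cannot be carried out, it abandons the round
and retraces its path to $s$.
\end{description}

\subsection{The Competitive Factor}

\begin{theorem}\label{main}
The strategy $h$--BAGS is $O(h+1)$--competitive for polygons with at most $h$
uncolored holes. Consequently, for $h\ge1$ the best deterministic competitive
ratio is $\Theta(h)$, with or without colors.
\end{theorem}

\begin{proof}
If $|\T|=0$, the robot does not move. Suppose that $0<|\T|\le L_0$, and consider
the first loop with $L\ge|\T|$. Then $\T\subset N(L)$. The set $N(L)$ is seen
from $s$, and every sight line that leaves it meets the loop. So the robot stops
after path length at most $22L\le44|\T|$.

Now suppose that $|\T|>L_0$. Step~1 costs at most $22L_0$, and a round with
parameter $L$ costs at most $2c_1(h+1)L$. By Theorem~\ref{round}, the first
round with $L\ge|\T|$ is completed and sees all of $\PP$. It has $L\le2|\T|$.
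Summing the geometric series bounds the total length by
\[
 \bigl(22+8c_1(h+1)\bigr)\,|\T|\enspace .
\]
The matching lower bound is Theorem~\ref{lower}.
\qed
\end{proof}

\begin{corollary}
There is a single strategy, not depending on $h$, that is
$O((h+1)\log^2(h+2))$--competitive on polygons with $h$ holes, for every $h$.
\end{corollary}

\begin{proof}
A round uses $h$ only in its budget. After Step~1, go through the pairs $(i,L)$
with $i\ge1$ and $L\in\{2L_0,4L_0,\dots\}$ in increasing order of the key
$i^22^iL$. For each pair, run a round with budget $c_12^iL$. The rounds with key
at most $K$ cost $\sum_iO(K/i^2)=O(K)$ in total. Any pair with $2^i\ge h+1$ and
$L\ge|\T|$ succeeds.
\qed
\end{proof}

% ---------------------------------------------------------------------------
\section{Conclusion and future work}

The deterministic competitive ratio for exploring polygons with at most $h$
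holes is $\Theta(h)$, and colors change it by at most a constant factor. We have
not optimized the constant, and we claim no improvement on the numerical factor
of about $610$ that \cite{GHK} reports for one colored hole.

Theorem~\ref{lower} uses an adaptive adversary and thin slanted holes. For
randomized strategies, and for orthogonal polygons, the gap between
$\Omega(\sqrt h)$ and $O(h)$ therefore remains. We also leave open whether the
logarithmic factors can be avoided when $h$ is unknown.

% ---------------------------------------------------------------------------
\appendix
\section{Appendix}

\subsection{Visibility in Simple Polygons (Proofs of Lemmas~\ref{window}
and~\ref{pocket})}\label{visibility}

\begin{proof}[of Lemma~\ref{window}]
Every point of $w$ sees $y$. Conversely, suppose that $\Gamma$ misses $w$. The
part of $w$ from $v$ to the next boundary point is a chord. It separates $y$
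from the other end of the shortest path, and hence from all of $\Gamma$. A sight
line from $y$ to $\Gamma$ would meet this chord. It would then run along the
line $yv$ and end on $w$, a contradiction.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{pocket}]
Let $\Gamma$ be the path and let $y\in R\setminus S$. Let $v_0,\dots,v_k=y$ be
the corners of the shortest path from a point $v_0\in\Gamma$ to $y$. Its first
segment is seen. By Lemma~\ref{window}, each later segment $(v_i,v_{i+1}]$ is
entirely seen or entirely unseen. Take the first unseen one and put $v=v_i$.
Then $v$ is seen, and $\Gamma$ misses the prolongation $w$ of $v_{i+1}v$.

Order the directions that point from $v$ into $R$ from wall to wall, beginning
on the side of $w$ that contains $\Gamma$. The directions in which $v$ sees
$\Gamma$ form a compact set and precede $w$ by less than $\pi$. Rotate and
reflect the plane so that the last of them points straight down and the order is
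counterclockwise. Then $w$ points into the right half--plane, and $vv_{i+1}$
into the left one.

Let $\ell$ run from $v$ straight up until the boundary first blocks it or
touches it from the left. Then $\ell\subset S$. On its left, $\ell$ cuts off a
simple polygon $U$ with angles less than $\pi$ at both ends of $\ell$. A
shortest path does not return to a segment it has left, so
$y\in U\setminus\ell$.

Suppose that $p\in\Gamma$ sees a point of $U\setminus\ell$. If $p\in U$, the
shortest path from $v$ to $p$ lies in $U$. Otherwise the sight line meets $\ell$
in a point $b$, the point $p$ is strictly right of the line of $\ell$, and the
shortest path from $v$ to $p$ lies in the triangle $vbp$. In both cases this
path starts in a direction later than straight down. Either it is straight or
Lemma~\ref{window} applies, so $v$ sees $\Gamma$ in that direction. This is a
contradiction.

Hence $U\setminus\ell$ is the component of $R\setminus S$ that contains $y$. It
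contains an initial piece of an edge of $R$ at the vertex $v$, so there are only
finitely many components.
\qed
\end{proof}

\subsection{Degenerate Squares}\label{degenerate}

For an arbitrary $L\ge|\T|$, let $N$ be the closure of
$\operatorname{int}\PP\cap\operatorname{int}Q$, and count the endpoints of gates
as vertices. As before, the interior of $N$ is connected and all its points are
within distance $3L$ of $s$ in $N$.

The set $N$ can fail to be a polygon only at a \emph{pinch}, a reflex vertex of
$\PP$ on $\partial Q$ both of whose edges enter the interior of $Q$. There, two
convex corners of $N$ occupy the same point. Since the interior of $N$ is
connected, the obstacle between them is a hole of $\PP$ that meets $\partial Q$
only in this point. So there are at most $h$ pinches. We regard the two corners
as distinct points, each visible only through its own sector. With this
convention Lemma~\ref{offline} and its proof are unchanged.

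Suppose that $S_t$ contains at most one corner of each pinch. Cut off an unseen
corner of each pinch by a small triangle disjoint from $S_t$. This turns $D$
into a polygon without changing any view up to time $t$. We apply
Lemmas~\ref{clean} and~\ref{barrier} and the time bound of Lemma~\ref{phase1} to
that polygon. The set $F$ then has at most $h$ additional segments.

The robot also interrupts HIKK at the first time $t^*$ at which both corners of
some pinch have been seen. We have $t^*>0$, since no point sees both. One of the
two corners is visible from $\gamma(t^*)$ and does not belong to $S_t$ for
$t=\max\{0,t^*-L\}$. The robot walks to that corner, removes a small triangle
disjoint from $S_t$ as a barrier, and resumes from time $t$. This costs $O(L)$
and eliminates the pinch.

Thus there are at most $2h$ barriers in total, and Phase~1 still ends with a
simple polygon after path length $O((h+1)L)$. In Phase~2, every point of
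$W_g\setminus g$ is seen through the plain gate $g$ from the interior of $Q$. It
therefore lies strictly beyond the line of $g$, and $R\cup W_g$ is still simple.
So Phase~2 applies unchanged, and Theorem~\ref{round} holds for every
$L\ge|\T|$.

\end{document}
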